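\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Remark*}{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\CCC}{\mathbb C}
\newcommand{\QQQ}{\mathbb Q}
\newcommand{\ZZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}

\begin{document}
\title{Fixed Vectors of Decomposition Groups and a Polynomial Bound
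  in Hilbert's Irreducibility Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  An irreducible polynomial $f(t,X)$ over the rationals remains
  irreducible at a positive integer which is bounded by a polynomial
  in the degree and the logarithmic height of $f$. This answers a
  question of D\`ebes and Walkowiak. The number of exceptional
  integers up to $B$ is at most such a polynomial times $B^{1/2}$,
  whereas the earlier general bounds are exponential in the degree.
  The proof works with small representations of the Galois group
  instead of its subgroups, and rests on an inequality of Hodge index
  type for neighbouring fibers of a cover.
\end{abstract}

\section{Introduction}

We prove a form of Hilbert's irreducibility theorem in which all
bounds are polynomial. Let $f(t,X)\in\ZZZ[t,X]$ have degree $n\ge2$ in
$X$ and degree at most $m$ in $t$, where $m\ge1$. Let $H$ be the
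largest absolute value of a coefficient of $f$. For $B\ge3$ denote by
$\Red_f(B)$ the set of integers $\bar t$ with $\abs{\bar t}\le B$ such
that $f(\bar t,X)$ is reducible over $\QQQ$ or has degree less than
$n$.

\begin{Theorem}\label{T:main}
  There is an absolute constant $C$ such that the following holds
  whenever $f$ is irreducible over $\QQQ(t)$.
  \begin{itemize}
  \item[(a)] $\abs{\Red_f(B)}\le
    Cm^{1/2}n^{7/2}\bigl(\log(nH)+m\log B\bigr)B^{1/2}$.
  \item[(b)] $\abs{\Red_f(B)}\le(mn\log 3H)^CB^{1/2}$.
  \item[(c)] $f(\bar t,X)$ is irreducible of degree $n$ for some
    positive integer
    \[
    \bar t\le Cm^3n^7\log^2(2mnH).
    \]
  \end{itemize}
\end{Theorem}

Part (c) answers the question of D\`ebes and Walkowiak \cite{DW},
whether the least good specialization is polynomially bounded in the
degree and in $\log H$. The polynomial $X^2-t$ shows that the exponent
$1/2$ is best possible. Information about the Galois group lowers this
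exponent, and the constants remain polynomial.

\begin{Theorem}\label{T:index}
  For each integer $J\ge2$ there is a constant $c(J)$ with the
  following property. If every intransitive subgroup of
  $\Gal(f(t,X)/\QQQ(t))$ has index at least $J$, then
  \[
  \abs{\Red_f(B)}\le(mn\log 3H\log B)^{c(J)}B^{1/J}.
  \]
\end{Theorem}

Section \ref{S:App} contains versions for several parameters, for
number fields, and for Galois groups.

We now explain where the difficulty lies. Let $G$ be the Galois group
of $f$ over $\QQQ(t)$. A reducible specialization yields a rational
point on the curve attached to an intransitive subgroup of $G$. By
Siegel's theorem, only curves of genus $0$ with at most two points at
infinity matter for large $\bar t$. M\"uller \cite{M:2orb},
\cite{M:fin} classified the resulting monodromy groups, and deduced
that the exceptional set is finite for many $G$. For $f=g(X)-t$ this
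set has recently been determined up to finitely many elements, see
\cite{BKN} and \cite{Koe}. These results do not bound the finitely
many remaining elements, so they do not locate a good specialization.

For this one has to count points on all the curves. But their degrees
can be exponential in $n$. If $G$ is the symmetric group, then a
factor of degree $n/2$ corresponds to a cover of degree
$\binom n{n/2}$. The known bounds for the number of points on such a
curve are trivial when $B$ is polynomial in $n$.

Our argument does not use the degrees of these curves. An intransitive
subgroup fixes a vector in a nontrivial irreducible representation of
degree less than $n$. Thus each exceptional integer gives a unit
vector in a space of small dimension. If two integers are close at
some place of $\QQQ$, then their fibers can be identified, and the two
vectors have an inner product at this place. The product formula gives
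an inequality between these inner products. For integers in a short
interval the archimedean term is forced to be large, simply because
many vectors in a small space cannot be almost orthogonal. The
$p$--adic terms have unknown signs, and we control them by completing
a square.

The inequality is a form of the Hodge index theorem of Faltings
\cite{Fal} and Hriljac \cite{Hri}, and the use of such inequalities to
separate points goes back to Mumford \cite{Mum}. We prove it directly,
by interpolation determinants as in Bombieri--Pila \cite{BP} and
Heath-Brown \cite{HB}. Helfgott and Venkatesh \cite{HV} combined local
repulsion with sphere packing bounds on elliptic curves. The use of
positive definite kernels is modelled on the theory of spherical codes
\cite{DGS}. Neither Siegel's theorem nor the classification of the
finite simple groups enters the proofs of the two theorems above.

\tableofcontents

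\section{Specializations -- Notations, Definitions, and Elementary
  Results}\label{S:Not}

In Sections \ref{S:Not} to \ref{S:Proof} we only assume that $f$ is
separable over $\QQQ(t)$.

\begin{description}
\item[Constants:] The letter $C$ denotes absolute constants, and
  $c(J)$ denotes constants depending only on $J$. Their values may
  change from one occurrence to the next.

\item[Regular values:] Let $a_n(t)$ be the leading coefficient and
  $D(t)\in\ZZZ[t]$ the discriminant of $f$ with respect to $X$. The
  complex zeros of $a_nD$ are called \emph{singular}, and all other
  numbers \emph{regular}. There are at most $2mn$ singular values. Let
  $h$ be the maximum of $1$ and the numbers $\log\abs{D(\bar t)}$, for
  regular integers $\bar t$ with $\abs{\bar t}\le B$. The Sylvester
  determinant for $a_nD$ shows that
  \begin{equation}\label{Eq:h}
    h\le Cn\bigl(\log(nH)+m\log B\bigr).
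  \end{equation}

\item[The Galois closure:] Let $L$ be a splitting field of $f$ over
  $\QQQ(t)$, with Galois group $G$ of order $\nu$. We allow $L$ to
  contain new constants. Let $\cO$ be the integral closure of
  $\QQQ[t]$ in $L$. Fix a $\QQQ[t]$--basis $\omega_1,\dots,\omega_\nu$
  of $\cO$ which consists of elements integral over $\ZZZ[t]$.

\item[Fibers:] Regard $\bar\QQQ$ as a subfield of $\CCC$, and fix an
  embedding into $\bar\QQQ_p$ for each prime $p$. The valuation $v_p$
  is normalized by $v_p(p)=1$. The \emph{fiber} over a regular integer
  $\bar t$ is the set of homomorphisms $P:\cO\to\bar\QQQ$ with
  $P(t)=\bar t$. The group $G$ acts simply transitively on it by
  $Pg=P\circ g$, and this action commutes with that of
  $\Gal(\bar\QQQ/\QQQ)$. Each element of $\cO$ has a Taylor expansion
  at $P$ in powers of $t-\bar t$.

\item[Decomposition groups:] The decomposition group of $P$ consists
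  of those $g\in G$ for which $Pg$ is Galois conjugate to $P$. Up to
  conjugacy it depends only on $\bar t$, and we write $G_{\bar t}$ for
  it. As a permutation group on the roots, it is the Galois group of
  $f(\bar t,X)$ over $\QQQ$.
\end{description}

The first lemma gives a $p$--adic disc over which the cover splits.

\begin{Lemma}\label{L:sheets}
  Let $\bar t$ be a regular integer, $\delta=v_p(D(\bar t))$, and
  $z=(t-\bar t)/p^\delta$. There is a finite extension of $\QQQ_p$,
  with valuation ring $\fo$, such that $L$ has $\nu$ embeddings over
  $\QQQ(t)$ into the field of fractions of $\fo[[z]]$. Each of them
  maps all $\omega_b$ into $\fo[[z]]$.
\end{Lemma}

\begin{proof}
  Take a splitting field of $f(\bar t,X)$ over $\QQQ_p$, and let $x$
  be a root. First suppose that $x\in\fo$. Write
  $f(\bar t,X)=(X-x)f_1(X)$ and $\epsilon=f_1(x)$. Then
  $D(\bar t)=\epsilon^2\disc(f_1)$, so $\epsilon^2$ divides
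  $p^\delta$. Substitute $t=\bar t+p^\delta z$ and $X=x+\epsilon w$ in
  $f=0$, and divide by $\epsilon^2$. We get an equation
  \[
  w+w^2q_1(w)+zq_2(z,w)=0
  \]
  with polynomials $q_1,q_2$ over $\fo$. It has a solution
  $w\in z\fo[[z]]$. If $x\notin\fo$, apply the same argument to the
  root $1/x$ of $X^nf(t,1/X)$, which has the same discriminant as a
  form of degree $n$. So $f$ splits over the field of fractions of
  $\fo[[z]]$. The last assertion holds because $\fo[[z]]$ is
  integrally closed and contains $\ZZZ[t]$.
\end{proof}

We call these embeddings \emph{$p$--adic sheets}. If $\bar t'$ is a
regular integer with $v_p(\bar t'-\bar t)>\delta$, then evaluation at
$t=\bar t'$ is a $G$--equivariant bijection from the set of sheets to
the fiber over $\bar t'$.

\begin{Lemma}[Welch \cite{Wel}]\label{L:Welch}
  If $\xi_1,\dots,\xi_N$ are unit vectors in a unitary space of
  dimension $d$, then $\sum_{i,j}\abs{\ip{\xi_i}{\xi_j}}^2\ge N^2/d$.
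\end{Lemma}

\begin{proof}
  Let $S$ be the sum of the orthogonal projections onto the lines
  $\CCC\xi_i$. The left hand side is $\tr(S^2)\ge(\tr S)^2/d$.
\end{proof}

Fix an integer $J\ge2$. For $R\ge64$, an \emph{$R$--interval} is a
real interval of length $R^{1-1/J}/8$ which contains a point at
distance at least $2R$ from all singular values.

\begin{Lemma}\label{L:cover}
  Let $\cB$ be a set of integers in $[-B,B]$, and $N\ge1$. If each
  $R$--interval with $64\le R\le B$ contains at most $N$ elements of
  $\cB$, then $\abs{\cB}\le CJN(mn)^{1-1/J}B^{1/J}$.
\end{Lemma}

\begin{proof}
  Set $\kappa=2mn$. Let $R$ run through those of the numbers
  $B,B/2,B/4,\dots$ which are at least $64$. Assign to $\bar t\in\cB$
  the largest such $R$ for which $\bar t$ has distance at least $2R$
  from all singular values. If there is none, then $B<64$, or $\bar t$
  is within distance $256$ of a singular value. This happens for at
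  most $C\min(\kappa,B)\le C\kappa^{1-1/J}B^{1/J}$ integers.

  The elements assigned to $R$ lie in $[-B,B]$. If $R<B$, they also
  lie in a union of $\kappa$ intervals of length $8R$. So they are
  covered by at most $C\min(B,\kappa R)R^{1/J-1}$ $R$--intervals. Sum
  the two geometric series for $R\le B/\kappa$ and $R>B/\kappa$.
\end{proof}

\section{Specializations with a Fixed Vector}

\subsection{Previous Results}

Cohen \cite{Coh} used the large sieve to bound $\abs{\Red_f(B)}$ by a
multiple of $B^{1/2}\log B$, for fixed $f$. Schinzel and Zannier
\cite{SZ} gave an explicit bound for the least good specialization.
Walkowiak \cite{Wal} obtained an estimate of the shape
\[
\abs{\Red_f(B)}\le 2^{Cn}(m\log3H\log B)^CB^{1/2}.
\]
This has been refined and extended to global fields by Paredes and
Sasyk \cite{PS}, and by Cluckers, D\`ebes, Hendel, Nguyen, and
Vermeulen \cite{CDHNV}. The factor $\log B$ is removed there, but the
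dependence on $n$ is still exponential.

D\`ebes and Walkowiak \cite{DW} bound the least good specialization
polynomially in $\log H$ and a power of the degree. The exponent is an
invariant of the permutation group $G$, which they show to be bounded
for many classes of groups. As far as we know, no polynomial bound was
available for arbitrary $G$. Castillo and Dietmann \cite{CD} showed
that a subgroup of index $J$ accounts for $O(B^{1/J+\varepsilon})$
specializations, where the constant depends on the degree.

\subsection{Counting Result}

All our applications come from the next theorem. Note that the order
of $G$ does not occur in it.

\begin{Theorem}\label{T:rep}
  Let $\rho$ be a nontrivial irreducible complex representation of
  $G$, of degree $d$. Consider the regular integers $\bar t$ with
  $\abs{\bar t}\le B$.
  \begin{itemize}
  \item[(a)] The number of those for which $G_{\bar t}$ fixes a
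    nonzero vector of $\rho$ is at most $Cd^2h\sqrt{mnB}$.
  \item[(b)] Let $J\ge2$. The number of those for which $G_{\bar t}$
    fixes a vector whose $G$--orbit has at least $J$ elements is at
    most
    \[
    (2d\log B)^{c(J)}h\,(mn)^{1-1/J}B^{1/J}.
    \]
  \end{itemize}
\end{Theorem}

The proof occupies the next two sections. Section \ref{S:Ineq} is
arithmetic, and Section \ref{S:Proof} uses only the representation
theory of finite groups.

\section{An Inequality for Neighbouring Fibers}\label{S:Ineq}

\subsection{Statement}

Let $1\le\ell\le R/4$. Let $I$ be a real interval of length $\ell$,
and $t_0\in I$ a point such that the disc $U=\{z:\abs{z-t_0}<2R\}$
contains no singular value. Let $t_1,\dots,t_N$ be distinct integers
in $I\cap[-B,B]$, with fibers $F_1,\dots,F_N$. Let $u_i$ be a real
function on $F_i$, and set $\norm{u_i}^2=\sum_Pu_i(P)^2$. We define
pairings of these functions at each place.

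\paragraph{The infinite place.} There are $\nu$ \emph{complex sheets},
that is embeddings of $\cO$ into the ring of holomorphic functions on
$U$ with $t\mapsto z$. Each sheet meets each $F_i$ in one point. Let
$\ip{u_i}{u_j}_\infty$ be the sum, over all sheets, of the product of
the values of $u_i$ and $u_j$ at these points.

Set $\pi(t)=\prod_i(t-t_i)$ and
$\Omega=\{z\in\CCC:\abs{\pi(z)}<R^N\}$. This open set lies between the
discs about $t_0$ of radii $R-\ell$ and $R+\ell$. It is connected,
because each component contains a zero of $\pi$. Its boundary is
smooth, because the zeros of $\pi'$ lie in $I$. Let $\gamma(z,z')$ be
its Green function, and put
\[
\gamma_{ij}=\gamma(t_i,t_j)\quad(i\ne j),\qquad
\gamma_{ii}=\lim_{z\to t_i}\bigl(\gamma(z,t_i)+\log\abs{z-t_i}\bigr).
\]
The maximum principle gives
$\sum_j\gamma(z,t_j)=\log(R^N/\abs{\pi(z)})$. Therefore
\begin{equation}\label{Eq:rowsum}
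  \sum_j\gamma_{ij}=N\log R-\sum_{j\ne i}\log\abs{t_i-t_j}.
\end{equation}
The Green function increases with the domain. For the disc of radius
$r$ about $0$ it is $\log\abs{r^2-z\bar z'}-\log(r\abs{z-z'})$.
Comparison with the two discs above yields
\begin{equation}\label{Eq:green}
  \abs{\gamma_{ii}-\log R}\le\tfrac12,\qquad
  \bigl|\gamma_{ij}+\log\abs{t_i-t_j}-\log R\bigr|\le\tfrac12\quad(i\ne j).
\end{equation}

\paragraph{The finite places.} Fix a prime $p$, and write
$\delta_i=v_p(D(t_i))$ and $v_{ij}=v_p(t_i-t_j)$. Call $i$ and $j$
\emph{$p$--equivalent} if $v_{ij}>\delta_i$. Since
$D(t_i)\equiv D(t_j)\pmod{t_i-t_j}$, this forces $\delta_i=\delta_j$,
and we have an equivalence relation. For each class apply Lemma
\ref{L:sheets} to one of its members. For $i,j$ in this class, define
$\ip{u_i}{u_j}_p$ as before, using the $p$--adic sheets. For
inequivalent $i,j$ set $\ip{u_i}{u_j}_p=0$. Finally, for $i\ne j$ put
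$w_{ij}(p)=\max(0,v_{ij}-\delta_i)\log p$. Clearly
\begin{equation}\label{Eq:w}
  \sum_pw_{ij}(p)\le\log\abs{t_i-t_j}.
\end{equation}

\begin{Proposition}\label{P:energy}
  Suppose that each $u_i$ is constant on Galois orbits and has sum
  $0$. Then
  \[
  \sum_{i,j}\gamma_{ij}\ip{u_i}{u_j}_\infty
  +\sum_{i\ne j}\sum_pw_{ij}(p)\ip{u_i}{u_j}_p
  \le h\sum_i\norm{u_i}^2.
  \]
\end{Proposition}

\subsection{The Determinant}

We begin the proof of Proposition \ref{P:energy}. By continuity and
homogeneity we may assume that the $u_i$ have integral values. Fix an
integer $\lambda_0$ larger than all $\abs{u_i(P)}$. Let $y$ be a large
integer, and set
\[
\lambda=y\lambda_0,\qquad\mu(P)=\lambda+yu_i(P)\quad(P\in F_i),\qquad
M=\sum_P\mu(P)=\nu N\lambda.
\]
We shall let $y$ tend to infinity. In the rest of this proof, the
numbers $c_1,c_2,\dots$ and the $O$--constants may depend on
everything except $y$.

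As the $u_i$ have sum $0$, we have
\begin{equation}\label{Eq:mu}
  \sum\mu(P)\mu(P')=\nu\lambda^2+y^2\ip{u_i}{u_j},\qquad
  \sum_{P\in F_i}\binom{\mu(P)}2=\nu\binom\lambda2+\frac{y^2}2\norm{u_i}^2.
\end{equation}
Here the first sum runs over the pairs $(P,P')\in F_i\times F_j$ on a
common sheet, and the pairing is the one at the place in question.

Consider the $M$ linear forms on $\cO$ given by the Taylor
coefficients of order less than $\mu(P)$ at the points $P$. We call
them \emph{rows}. Since $\mu$ is Galois invariant, their common kernel
is an ideal $\fa$ of codimension $M$ over $\QQQ$, and the rows are a
basis of the space of $\bar\QQQ$--valued linear forms on $\cO/\fa$.

Let $\mathfrak d$ be the pole divisor of $t$ in $L$. Its degree over
$\QQQ$ is $\nu$. By the Riemann--Roch theorem, the space $\mathcal L$
of functions with poles bounded by $(N\lambda+c_1)\mathfrak d$ maps
onto $\cO/\fa$, for a suitable $c_1$. Write an element of $\mathcal L$
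as $\sum q_b(t)\omega_b$. Taking traces against the dual basis shows
that $\deg q_b\le N\lambda+c_2$. Hence $\cO/\fa$ is spanned by the
functions
\begin{equation}\label{Eq:basis}
  t^a\pi(t)^k\omega_b,\qquad
  0\le a<N,\quad0\le k<\lambda+c_3,\quad1\le b\le\nu.
\end{equation}
Choose $\varphi_1,\dots,\varphi_M$ among them which form a basis of
$\cO/\fa$. Let $\Delta$ be the determinant obtained by applying the
rows to these functions. Then $\Delta\ne0$. The Galois group of $\QQQ$
permutes the rows, so $\Delta^2\in\QQQ$, and
\begin{equation}\label{Eq:prod}
  \log\abs\Delta=\sum_pv_p(\Delta)\log p.
\end{equation}

We use the usual description of such determinants as limits. Replace
the $\mu(P)$ rows at $P$ by the values at $\mu(P)$ variable points on
the sheet through $P$. Divide the determinant by the Vandermonde
product of each of these groups of variables, and let each group tend
to its point $P$. Up to sign, the result is the determinant of the
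Taylor coefficients.

\subsection{The Finite Places}

Fix $p$. For a set $K$ of integers and $e\ge0$ define
\begin{align*}
  S(K,e)={}&\sum_{i<j}\Bigl(\nu\lambda^2(v_{ij}-e)
  +y^2\max(0,v_{ij}-\delta_i)\ip{u_i}{u_j}_p\Bigr)\\
  &-\sum_i\Bigl(e\nu\binom\lambda2+\frac{y^2}2\delta_i\norm{u_i}^2\Bigr),
\end{align*}
where the sums run over the indices with $t_i,t_j\in K$.

Let $K=a+p^e\ZZZ$ be a residue class which contains some $t_i$. Call
it \emph{shallow} if $\delta_i\ge e$. This does not depend on the
choice of $t_i\in K$. Set
\[
\Lambda_K=\sum_b\ZZZ\bigl[(t-a)/p^e\bigr]\,\omega_b.
\]
By a \emph{$K$--determinant} we mean a square determinant formed with
all the rows which belong to points over the $t_i\in K$.

\begin{Claim}\label{C:padic}
  If $K=a+p^e\ZZZ$ is shallow, then each $K$--determinant of elements
  of $\Lambda_K$ has valuation at least $S(K,e)$.
\end{Claim}

\begin{proof}
  We use downward induction on $e$. There are no shallow classes for
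  large $e$. Split $K$ into classes $K'=a'+p^{e+1}\ZZZ$, and discard
  those containing no $t_i$. If $t_i$ and $t_j$ lie in different
  classes $K'$, then $v_{ij}=e\le\delta_i$. So
  $S(K,e)=\sum_{K'}S(K',e)$. By Laplace expansion it suffices to show
  that each $K'$--determinant of elements of $\Lambda_K$ has valuation
  at least $S(K',e)$.

  First suppose that $K'$ is shallow and contains $N'$ of the $t_i$.
  Put $z=(t-a')/p^{e+1}$. The module $\Lambda_K$ is spanned over
  $\ZZZ$ by the elements $p^kz^k\omega_b$, and
  $z^k\omega_b\in\Lambda_{K'}$. By multilinearity we may assume that
  the determinant is formed with $\nu\lambda N'$ distinct such
  elements. Each value of $k$ occurs at most $\nu$ times. So we can
  take out a power of $p$ with exponent at least
  \[
  \nu\binom{\lambda N'}2=\nu\lambda^2\binom{N'}2+N'\nu\binom\lambda2
  =S(K',e)-S(K',e+1),
  \]
  and the induction hypothesis applies to what is left.

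  Now suppose that $K'$ is not shallow. Then $\delta_i=e$ for all
  $t_i\in K'$, and these indices form one $p$--equivalence class. Take
  for $a'$ the member used to define the sheets, and put
  $z=(t-a')/p^e$ and $z_i=(t_i-a')/p^e$. By Lemma \ref{L:sheets}, the
  elements of $\Lambda_K$ are given on each sheet by series in
  $\fo[[z]]$. Apply Laplace expansion again, this time according to
  the sheets. Consider one sheet, and let $\mu_i$ be the value of
  $\mu$ at its point over $t_i$.

  The determinant of the values of series from $\fo[[z]]$ at
  independent variables is divisible by the Vandermonde product of
  these variables, and the quotient has coefficients in $\fo$. So the
  determinant of their Taylor coefficients with respect to $z$ is
  divisible by $\prod_{i<j}(z_i-z_j)^{\mu_i\mu_j}$. Passing from $z$
  to $t$ divides a coefficient of order $k$ by $p^{ek}$. Thus this
  sheet contributes a valuation of at least
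  \[
  \sum_{i<j}\mu_i\mu_j(v_{ij}-e)-e\sum_i\binom{\mu_i}2.
  \]
  By \eqref{Eq:mu}, the sum over all sheets is $S(K',e)$.
\end{proof}

The class $K=\ZZZ$ is shallow, and $\Lambda_\ZZZ$ contains the
functions \eqref{Eq:basis}. So $v_p(\Delta)\ge S(\ZZZ,0)$ for all $p$.
Since $\sum_p\delta_i\log p=\log\abs{D(t_i)}\le h$, equation
\eqref{Eq:prod} gives
\begin{multline}\label{Eq:lower}
  2\log\abs\Delta\ge\nu\lambda^2\sum_{i\ne j}\log\abs{t_i-t_j}\\
  +y^2\sum_{i\ne j}\sum_pw_{ij}(p)\ip{u_i}{u_j}_p
  -y^2h\sum_i\norm{u_i}^2.
\end{multline}

\subsection{The Infinite Place}

Introduce variables $z_1,\dots,z_M$, one for each row. Let
$\Psi(z_1,\dots,z_M)$ be the determinant whose $a$--th row consists of
the values of $\varphi_1,\dots,\varphi_M$ at $z_a$, on the complex
sheet of that row. Write $a\sim b$ if the rows $a$ and $b$ belong to
the same sheet. The function $\Psi$ is holomorphic on $U^M$, and it
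vanishes if $z_a=z_b$ for some $a\sim b$ with $a\ne b$.

On $\bar\Omega$, the functions \eqref{Eq:basis} are bounded by
$c_4R^{Nk}$. The sum of the exponents $k$ of the chosen functions is
at most $\nu N(\lambda+c_3)^2/2$. Hence
\[
A:=\log\max_{\bar\Omega^M}\abs\Psi
\le\tfrac12\nu N^2\lambda^2\log R+O(y\log y).
\]
For distinct points $z_a\in\Omega$ we have
\begin{equation}\label{Eq:schwarz}
  \log\abs{\Psi(z_1,\dots,z_M)}+\sum_{a<b,\ a\sim b}\gamma(z_a,z_b)\le A.
\end{equation}
Indeed, the left hand side is subharmonic in $z_1$, because the
logarithmic poles are cancelled by zeros of $\Psi$. So it does not
decrease if we replace $z_1$ by a suitable boundary point. There the
terms $\gamma(z_1,z_b)$ vanish. Continue in the same way with
$z_2,\dots,z_M$.

In \eqref{Eq:schwarz}, let each variable tend to the integer $t_i$ of
its row. Using \eqref{Eq:mu} we obtain
\[
2\log\abs\Delta+\sum_{i,j}\gamma_{ij}
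\bigl(\nu\lambda^2+y^2\ip{u_i}{u_j}_\infty\bigr)\le2A+O(y).
\]
Together with \eqref{Eq:rowsum} this becomes
\begin{equation}\label{Eq:upper}
  2\log\abs\Delta\le\nu\lambda^2\sum_{i\ne j}\log\abs{t_i-t_j}
  -y^2\sum_{i,j}\gamma_{ij}\ip{u_i}{u_j}_\infty+O(y\log y).
\end{equation}
The terms with $\lambda^2$ in \eqref{Eq:lower} and \eqref{Eq:upper}
are equal. Subtract, divide by $y^2$, and let $y\to\infty$. This
proves Proposition \ref{P:energy}.\qed

\subsection{Nonnegative Matrix Coefficients}

Fix one complex sheet. Let $P_i$ be its point over $t_i$, and
$G_i\le G$ the decomposition group of $P_i$. These groups do not
change if we discard some of the $t_i$. Set
\[
\alpha=\log(R/\ell)-\tfrac12,\qquad\beta=\log R+\tfrac12.
\]

\begin{Proposition}\label{P:kernel}
  Let $W$ be a unitary representation of $G$, and let $x_i\in W$ be
  fixed by $G_i$. Suppose that all the numbers
  $\Phi_{ij}(g)=\ip{gx_i}{x_j}$ are real and nonnegative. Let
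  $\Phi_{ij}^0$ be the mean value of $\Phi_{ij}$ on $G$. Then
  \[
  \alpha\sum_{i,j}\Phi_{ij}(1)\le
  \beta\sum_{i,j}\Phi_{ij}^0+h\sum_i\Phi_{ii}(1).
  \]
\end{Proposition}

\begin{proof}
  Let $x_i'$ be the projection of $x_i$ to the orthogonal complement
  of the $G$--fixed vectors. Then
  $\ip{gx_i'}{x_j'}=\Phi_{ij}(g)-\Phi_{ij}^0$. For $w\in W$ define
  \[
  u_i(P_ig)=\operatorname{Re}\ip{g^{-1}x_i'}{w}\qquad(g\in G).
  \]
  This function has sum $0$. It is constant on the Galois orbits,
  which are the sets $P_iG_ig$. Apply Proposition \ref{P:energy}, sum
  over an orthonormal basis $w$ of the real space $W$, and divide by
  $\nu$.

  The complex sheets match $P_ig$ with $P_jg$. So
  $\ip{u_i}{u_j}_\infty$ turns into $\Phi_{ij}(1)-\Phi_{ij}^0$, and
  $\norm{u_i}^2$ into a number which is at most $\Phi_{ii}(1)$. If $i$
  and $j$ are $p$--equivalent, then by equivariance there is
  $g_0\in G$ such that the $p$--adic sheets match $P_ig$ with
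  $P_jg_0g$. So $\ip{u_i}{u_j}_p$ turns into
  $\Phi_{ij}(g_0)-\Phi_{ij}^0\ge-\Phi_{ij}^0$. In view of
  \eqref{Eq:w} we get
  \[
  \sum_{i,j}\gamma_{ij}\Phi_{ij}(1)\le
  \sum_{i,j}\gamma_{ij}\Phi_{ij}^0
  +\sum_{i\ne j}\log\abs{t_i-t_j}\,\Phi_{ij}^0+h\sum_i\Phi_{ii}(1).
  \]
  Now use \eqref{Eq:green}. It shows in particular that
  $\gamma_{ij}\ge\alpha$ for all $i$ and $j$.
\end{proof}

\section{Proof of Theorem \ref{T:rep}}\label{S:Proof}

Fix $J\ge2$, with $J=2$ for part (a). Let $I$ be an $R$--interval with
$64\le R\le B$. Its length $\ell=R^{1-1/J}/8$ satisfies
$1\le\ell\le R/4$, so Section \ref{S:Ineq} applies. Let
$t_1,\dots,t_N\in I$ be integers of the kind counted in the theorem.
By Lemma \ref{L:cover} it suffices to bound $N$.

\subsection{Projections}

Let $\cR$ be a set of pairwise inequivalent irreducible unitary
representations $\sigma$ of $G$, of degrees $d_\sigma$. For each $i$
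and $\sigma$ choose a space of $G_i$--fixed vectors in $\sigma$, and
let $\Pi_i^\sigma$ be the orthogonal projection onto it. Put
\[
s_{ij}=\sum_{\sigma\in\cR}d_\sigma\tr(\Pi_i^\sigma\Pi_j^\sigma)\ge0,
\qquad r=J-\frac1{\log B}.
\]

\begin{Lemma}\label{L:moment}
  If $\sum_{i,j}s_{ij}^k\ge r^kN^2$ for some integer $k\ge1$, then
  $N\le2h\max_is_{ii}^{k+1}$.
\end{Lemma}

\begin{proof}
  Let $G$ act by left multiplication on
  $E=\bigoplus_\sigma\End(\sigma)$, with the inner product
  $\sum_\sigma d_\sigma\tr(A_\sigma B_\sigma^*)$. The vector
  $\eta_i=(\Pi_i^\sigma)_\sigma$ is fixed by $G_i$, and
  $\ip{\eta_i}{\eta_j}=s_{ij}$. We have
  \[
  \ip{g\eta_i}{\eta_j}=
  \sum_\sigma d_\sigma\tr\bigl(\sigma(g)\Pi_i^\sigma\Pi_j^\sigma\bigr).
  \]
  So Schur's orthogonality relations give
  \[
  \frac1\nu\sum_{g\in G}\abs{\ip{g\eta_i}{\eta_j}}^2
  =\sum_\sigma d_\sigma\tr(\Pi_i^\sigma\Pi_j^\sigma\Pi_i^\sigma)=s_{ij}.
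  \]
  Now take $W=E\otimes\bar E\otimes E^{\otimes(k-1)}$, where $G$ acts
  on the first two factors only, and
  $x_i=\eta_i\otimes\bar\eta_i\otimes\eta_i^{\otimes(k-1)}$. Then
  \[
  \Phi_{ij}(g)=\abs{\ip{g\eta_i}{\eta_j}}^2s_{ij}^{k-1}\ge0,\qquad
  \Phi_{ij}(1)=s_{ij}^{k+1},\qquad\Phi_{ij}^0=s_{ij}^k.
  \]
  The hypothesis and H\"older's inequality show that
  $\sum s_{ij}^{k+1}\ge r\sum s_{ij}^k$. Thus Proposition
  \ref{P:kernel} yields
  \[
  (r\alpha-\beta)\sum_{i,j}s_{ij}^k\le hN\max_is_{ii}^{k+1}.
  \]
  We have $r\ge1$, $R\le B$, and $\alpha\ge\frac1J\log R+\frac32$.
  Therefore $r\alpha\ge\log R-\frac1J+\frac32\ge\beta+\frac12$. The
  claim follows from $\sum s_{ij}^k\ge N^2$.
\end{proof}

\subsection{Proof of Part (a)}

We may assume that $\rho$ is unitary. Choose unit vectors $\xi_i$ of
$\rho$ fixed by $G_i$. Let $\cR$ consist of the trivial representation
and $\rho$. Take the identity in the former, and the projection onto
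$\CCC\xi_i$ in the latter. Then
$s_{ij}=1+d\abs{\ip{\xi_i}{\xi_j}}^2$, so $\sum s_{ij}\ge2N^2$ by
Lemma \ref{L:Welch}. Lemma \ref{L:moment} with $k=1$ gives
\[
N\le2h(1+d)^2\le8hd^2.
\]
Now apply Lemma \ref{L:cover}.\qed

\subsection{Proof of Part (b)}

Choose unit vectors $\xi_i$ fixed by $G_i$ whose $G$--orbits have at
least $J$ elements. We distinguish two cases.

\paragraph{$d\ge6J$.} Take $\cR=\{\rho\}$ and the projections onto the
lines $\CCC\xi_i$. So $s_{ij}=d\abs{\ip{\xi_i}{\xi_j}}^2$. Set $k=6J$.
The unit vectors $\xi_i^{\otimes k}$ lie in the $k$--th symmetric
power, whose dimension is
\[
\binom{d+k-1}k\le\frac{(2d)^k}{k!}\le\Bigl(\frac{6d}k\Bigr)^k
=\Bigl(\frac dJ\Bigr)^k.
\]
Lemma \ref{L:Welch} gives $\sum s_{ij}^k\ge J^kN^2$. Hence
$N\le2hd^{6J+1}$ by Lemma \ref{L:moment}.

\paragraph{$d<6J$.} Let $\cR$ be the set of irreducible constituents
of $V=\bigoplus_{a=0}^{J-1}\rho^{\otimes a}$, and let $\Pi_i^\sigma$
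be the projection onto the full space $\sigma^{G_i}$ of fixed vectors.
We first show that $s_{ii}\ge J$.

Let $V_i$ be the submodule of $V$ generated by
$(1,\xi_i,\dots,\xi_i^{\otimes(J-1)})$. Take $J$ distinct vectors in
the orbit of $\xi_i$, and a linear form which has distinct values on
them. A Vandermonde determinant shows that $\dim V_i\ge J$. On the
other hand, $V_i$ is a quotient of the permutation module on the
cosets of $G_i$. So it contains $\sigma$ at most $\dim\sigma^{G_i}$
times, and
\[
J\le\dim V_i\le\sum_{\sigma\in\cR}d_\sigma\dim\sigma^{G_i}=s_{ii}.
\]

The dimension of the space $E$ and the numbers
$\norm{\eta_i}^2=s_{ii}$ are at most $(\dim V)^2$, which is bounded in
terms of $J$. So we can divide the indices into at most
$(2\log B)^{c(J)}$ classes such that
$\norm{\eta_i-\eta_j}^2\le1/\log B$ within each class. There we have
\[
s_{ij}=\tfrac12\bigl(s_{ii}+s_{jj}-\norm{\eta_i-\eta_j}^2\bigr)\ge r.
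\]
Lemma \ref{L:moment} with $k=1$ shows that each class has at most
$c(J)h$ elements.

In both cases $N\le(2d\log B)^{c(J)}h$, and Lemma \ref{L:cover}
finishes the proof.\qed

\section{Applications to Hilbert's Irreducibility Theorem}\label{S:App}

There are at most $\min(2mn,2B+1)$ singular integers in $[-B,B]$. This
number is absorbed by all the bounds below, so we may ignore these
integers.

\begin{Corollary}\label{C:orbits}
  Let $f$ be separable, and let $G$ act on a finite set $\Theta$. Then
  $G_{\bar t}$ has the same orbits on $\Theta$ as $G$ for all but at
  most $C\abs\Theta^2h\sqrt{mnB}$ integers $\bar t\in[-B,B]$.
\end{Corollary}

\begin{proof}
  If $G_{\bar t}$ has more orbits than $G$, then it fixes a nonzero
  vector in a nontrivial irreducible constituent of the permutation
  module. The squares of the degrees of these constituents sum to at
  most $\abs\Theta^2$. Apply Theorem \ref{T:rep}(a).
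\end{proof}

\subsection{Proof of Theorems \ref{T:main} and \ref{T:index}}

Theorem \ref{T:main}(a) follows from \eqref{Eq:h} and Corollary
\ref{C:orbits}, where $\Theta$ is the set of roots of $f$.

For (c) set $\Lambda=\log(2mnH)$ and $B=C_1m^3n^7\Lambda^2$, with a
large absolute constant $C_1$. Then $\log B\le\log C_1+9\Lambda$. So
(a) gives $\abs{\Red_f(B)}\le C(10+\log C_1)B/\sqrt{C_1}$, which is
less than $B-1$ if $C_1$ is large enough.

Next we prove Theorem \ref{T:index}. If $G_{\bar t}$ is intransitive,
then it fixes a vector $\xi\ne0$ in one of the fewer than $n$
nontrivial irreducible summands of the permutation module. The
stabilizer of $\xi$ fixes a nonconstant function on the roots, so it
is intransitive. Hence the orbit of $\xi$ has at least $J$ elements,
and Theorem \ref{T:rep}(b) applies.

It remains to prove Theorem \ref{T:main}(b). Let $\rho$ be a
nontrivial irreducible summand of the permutation module. Unless
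$\rho$ is a character of order $2$, the orbit of each nonzero vector
has at least $3$ elements. Then Theorem \ref{T:rep}(b) with $J=3$
gives the required bound, because
$(\log B)^{c(3)}B^{1/3}\le CB^{1/2}$.

So let $\rho$ have order $2$. Its kernel has two orbits
$\Theta_1,\Theta_2$ on the roots, and $G$ interchanges them. Choose an
integer $0\le b\le n$ such that
\[
\vartheta=\prod_{x\in\Theta_1}(b-a_nx)-\prod_{x\in\Theta_2}(b-a_nx)\ne0.
\]
Then $q=\vartheta^2$ lies in $\ZZZ[t]$ and is not a square in
$\QQQ(t)$. If $G_{\bar t}\le\ker\rho$, then $q(\bar t)$ is a square.
At a complex value $z$ of $t$ we have
$\abs{a_nx}\le2(m+1)H\max(1,\abs z)^m$. So $\deg q\le mn$, and the
logarithmic height of $q$ is at most $Cn\log(2mnH)$.

Write $q=q_0q_1^2$ in $\ZZZ[t]$, where $q_0$ has no multiple roots.
Apart from the zeros of $q_1$, we have to count the set $\cB$ of
integers $\bar t\in[-B,B]$ for which $q_0(\bar t)$ is a square. It is
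empty if $q_0$ is constant. Otherwise let $Z$ be twice the product of
the leading coefficient and the discriminant of $q_0$. By the standard
bound for the height of a factor, there is a number
$Y\le(mn\log3H)^C$ which exceeds both $(mn)^2$ and $\log\abs Z$.

For $p\nmid Z$, Weil's bound for character sums shows that $\cB$ meets
at most $n_p=p/2+mn\sqrt p$ classes modulo $p$. Summing over the
primes $Y<p\le Q$ which do not divide $Z$, we get
\[
\sum\frac{\log p}{n_p}\ge2\log(Q/Y)-C.
\]
For $Q=C_2Y\sqrt B$, with a large absolute constant $C_2$, this
exceeds $\log(2B)+1$. Gallagher's larger sieve \cite{Gal} states that
\[
\abs\cB\le\frac{\sum\log p-\log(2B)}{\sum(\log p)/n_p-\log(2B)}
\]
if the denominator is positive. Hence $\abs\cB\le CQ$, and the proof
is complete.\qed

\subsection{Several Parameters and Number Fields}

\begin{Theorem}
  Let $f\in\ZZZ[t_1,\dots,t_s,X]$ be irreducible over
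  $\QQQ(t_1,\dots,t_s)$, of degree $n\ge2$ in $X$, of total degree at
  most $m$ in the $t_i$, and of height $H$. Among the integral points
  $\mathbf b\in[-B,B]^s$, the proportion for which $f(\mathbf b,X)$ is
  not irreducible of degree $n$ is at most
  \[
  Csm^{3/2}n^{7/2}\log(2smnHB)\,B^{-1/2}.
  \]
\end{Theorem}

\begin{proof}
  Call $\mathbf b$ good if $f(\mathbf b,X)$ is irreducible of degree
  $n$. Suppose we replace one coordinate of a good point by a variable
  $t$, and the other coordinates are bounded by $B'\ge1$. We obtain a
  polynomial which is irreducible over $\QQQ(t)$ and has height at
  most $H((s+1)B')^m$.

  Good points exist by Hilbert's theorem. Choose a good point
  $\mathbf b^*$ for which $\sum\abs{b_i^*}$ is minimal, and let
  $B_0=\max(2,\abs{b_1^*},\dots,\abs{b_s^*})$. Theorem
  \ref{T:main}(c), applied to the largest coordinate, gives
  $B_0\le Cm^5n^7\log^2(2smnHB_0)$. Hence $\log B_0\le C\log(2smnH)$.

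  Now pass from $\mathbf b^*$ to $\mathbf b$ by replacing one
  coordinate after the other. If $\mathbf b$ is not good, then there
  is a first step $k$ which leads from a good point to one which is
  not good. Given $k$ and $b_1,\dots,b_{k-1}$, Theorem
  \ref{T:main}(a) leaves at most
  $Cm^{3/2}n^{7/2}\log(2smnHB)B^{1/2}$ possibilities for $b_k$. Sum
  over $k$.
\end{proof}

\begin{Corollary}
  Let $\theta$ be an algebraic integer with minimal polynomial $q$ of
  degree $e$. Let $F\in\ZZZ[Y,t,X]$ have degree less than $e$ in $Y$,
  at most $m$ in $t$, and $n\ge2$ in $X$. Let $H$ bound the
  coefficients of $q$ and $F$. If $F(\theta,t,X)$ is irreducible over
  $\QQQ(\theta,t)$, then $F(\theta,\bar t,X)$ is irreducible over
  $\QQQ(\theta)$ for all but at most $(emn\log3H\log B)^CB^{1/2}$
  integers $\bar t\in[-B,B]$.
\end{Corollary}

\begin{proof}
  Let $f$ be the product of the distinct irreducible factors,
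  involving $X$, of
  \[
  q(X)\prod_{q(\theta')=0}F(\theta',t,X)\in\ZZZ[t,X].
  \]
  Its degrees and its logarithmic height are at most $(emn\log3H)^C$.
  Its Galois group is transitive on the $en$ pairs $(\theta',x)$ with
  $q(\theta')=0$ and $F(\theta',t,x)=0$. Let $\bar t$ be regular for
  $f$, and not a zero of the leading coefficient of $F(\theta,t,X)$.
  Then $F(\theta,\bar t,X)$ is irreducible over $\QQQ(\theta)$ if
  $G_{\bar t}$ is transitive on these pairs. Apply Corollary
  \ref{C:orbits}.
\end{proof}

\subsection{Galois Groups}

\begin{Corollary}
  Let $f$ be separable, and let $\cB$ be the set of regular integers
  $\bar t\in[-B,B]$ with $G_{\bar t}\ne G$.
  \begin{itemize}
  \item[(a)] $\abs\cB\le C\abs Gh\sqrt{mnB}$.
  \item[(b)] If $G$ is the alternating or symmetric group on the
    roots, then $\abs\cB\le Cn^{12}h\sqrt{mnB}$.
  \end{itemize}
\end{Corollary}

\begin{proof}
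  A proper subgroup fixes a nonzero vector in some nontrivial
  irreducible representation, and the squares of the degrees of all
  irreducible representations sum to $\abs G$. So (a) follows from
  Theorem \ref{T:rep}(a).

  In (b) we may assume $n\ge8$. By the classification of the finite
  simple groups, a $6$--transitive group contains the alternating
  group, see \cite{Cam}. Apply Corollary \ref{C:orbits} to the union
  of the set of $6$--tuples of distinct roots and the set of cosets of
  the alternating group in $G$.
\end{proof}

\begin{Remark*}
  For arbitrary separable $f$, the factor $\abs G$ in (a) cannot be
  replaced by a polynomial in $m$, $n$, and $\log H$. The example uses
  smooth numbers in the manner of \cite{BPZ}. Let
  \[
  f=\prod_{i=1}^k(X^2-t-i).
  \]
  Then $G$ is elementary abelian of order $2^k$, and
  $\log H\le Ck\log 2k$. Fix $A>1$, set $B=k^A$, and let $k\to\infty$.
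  By Dickman's theorem, a positive proportion of the integers up to
  $B$ have no prime factor larger than $k$. By averaging, there is
  $\varepsilon>0$, depending only on $A$, such that for at least
  $\varepsilon B$ positive integers $\bar t\le B$ there are
  $\varepsilon k$ or more such numbers among
  $\bar t+1,\dots,\bar t+k$. For large $k$ this exceeds the number of
  primes up to $k$. So a nonempty subproduct is a square, and
  $G_{\bar t}\ne G$. As $A$ is arbitrary, no bound
  $k^CB^{1/2}\log B$ can hold.
\end{Remark*}

\begin{thebibliography}{99}

\bibitem{BKN} A.~Behajaina, J.~K\"onig, D.~Neftin, \emph{The
    Davenport--Lewis--Schinzel problem on the reducibility of
    $f(X)-g(Y)$}, arXiv:2603.27728.

\bibitem{BP} E.~Bombieri, J.~Pila, \emph{The number of integral points
    on arcs and ovals}, Duke Math.\ J.\ \textbf{59} (1989), 337--357.

\bibitem{BPZ} H.~M.~Bui, K.~Pratt, A.~Zaharescu, \emph{A problem of
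    Erd\H os--Graham--Granville--Selfridge on integral points on
    hyperelliptic curves}, Math.\ Proc.\ Cambridge Philos.\ Soc.\
  \textbf{176} (2024).

\bibitem{Cam} P.~J.~Cameron, \emph{Finite permutation groups and
    finite simple groups}, Bull.\ London Math.\ Soc.\ \textbf{13}
  (1981), 1--22.

\bibitem{CD} A.~Castillo, R.~Dietmann, \emph{On Hilbert's
    irreducibility theorem}, Acta Arith.\ \textbf{180} (2017), 1--14.

\bibitem{CDHNV} R.~Cluckers, P.~D\`ebes, Y.~I.~Hendel, K.~H.~Nguyen,
  F.~Vermeulen, \emph{Improvements on dimension growth results and
    effective Hilbert's irreducibility theorem}, arXiv:2311.16871.

\bibitem{Coh} S.~D.~Cohen, \emph{The distribution of Galois groups and
    Hilbert's irreducibility theorem}, Proc.\ London Math.\ Soc.\ (3)
  \textbf{43} (1981), 227--250.

\bibitem{DW} P.~D\`ebes, Y.~Walkowiak, \emph{Bounds for Hilbert's
    irreducibility theorem}, Pure Appl.\ Math.\ Q.\ \textbf{4} (2008),
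  1059--1083.

\bibitem{DGS} P.~Delsarte, J.~M.~Goethals, J.~J.~Seidel,
  \emph{Spherical codes and designs}, Geom.\ Dedicata \textbf{6}
  (1977), 363--388.

\bibitem{Fal} G.~Faltings, \emph{Calculus on arithmetic surfaces},
  Ann.\ of Math.\ \textbf{119} (1984), 387--424.

\bibitem{Gal} P.~X.~Gallagher, \emph{A larger sieve}, Acta Arith.\
  \textbf{18} (1971), 77--81.

\bibitem{HB} D.~R.~Heath-Brown, \emph{The density of rational points
    on curves and surfaces}, Ann.\ of Math.\ \textbf{155} (2002),
  553--595.

\bibitem{HV} H.~A.~Helfgott, A.~Venkatesh, \emph{Integral points on
    elliptic curves and $3$-torsion in class groups}, J.\ Amer.\
  Math.\ Soc.\ \textbf{19} (2006), 527--550.

\bibitem{Hri} P.~Hriljac, \emph{Heights and Arakelov's intersection
    theory}, Amer.\ J.\ Math.\ \textbf{107} (1985), 23--38.

\bibitem{Koe} J.~K\"onig, \emph{Reducible fibers of polynomials over
    integers: the Hilbert--Siegel problem over $\QQQ$ and its
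    applications}, arXiv:2611.02434.

\bibitem{M:2orb} P.~M\"uller, \emph{Permutation groups with a cyclic
    two-orbits subgroup and monodromy groups of Siegel functions},
  arXiv preprint (2001).

\bibitem{M:fin} P.~M\"uller, \emph{Finiteness results for Hilbert's
    irreducibility theorem}, Ann.\ Inst.\ Fourier \textbf{52} (2002),
  983--1015.

\bibitem{Mum} D.~Mumford, \emph{A remark on Mordell's conjecture},
  Amer.\ J.\ Math.\ \textbf{87} (1965), 1007--1016.

\bibitem{PS} M.~Paredes, R.~Sasyk, \emph{Effective Hilbert's
    irreducibility theorem for global fields}, Israel J.\ Math.\
  \textbf{261} (2024).

\bibitem{SZ} A.~Schinzel, U.~Zannier, \emph{The least admissible value
    of the parameter in Hilbert's irreducibility theorem}, Acta
  Arith.\ \textbf{69} (1995), 293--302.

\bibitem{Wal} Y.~Walkowiak, \emph{Th\'eor\`eme d'irr\'eductibilit\'e
    de Hilbert effectif}, Acta Arith.\ \textbf{116} (2005), 343--362.

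\bibitem{Wel} L.~R.~Welch, \emph{Lower bounds on the maximum cross
    correlation of signals}, IEEE Trans.\ Inform.\ Theory \textbf{20}
  (1974), 397--399.

\end{thebibliography}
\end{document}
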